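\documentclass[reqno,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\gq}{{\mathfrak q}}
\newcommand{\no}{\nonumber}
\newcommand{\lb}{\label}
\newcommand{\f}{\frac}
\newcommand{\ol}{\overline}
\newcommand{\wti}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The Ratio $\lambda_{n+2}/\lambda_1$]{The Ball Maximizes the Dirichlet
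Eigenvalue Ratio $\lambda_{n+2}/\lambda_1$ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the conjecture that balls maximize the ratio
$\lambda_{n+2}/\lambda_1$ of Dirichlet eigenvalues among bounded domains in
$\bbR^n$. We prove it for all sufficiently large $n$, with no assumption on
the shape or the regularity of the domain. The proof settles the case of
equality and provides a remainder term which measures the distance of the
ground state from that of a ball. In addition, we verify the conjecture in
every dimension for domains with enough symmetry.
\end{abstract}

\maketitle

\section{Introduction}\lb{s1}

The aim of this paper is to determine, in all sufficiently high dimensions
$n$, the best upper bound for the $(n+2)$-nd eigenvalue of the Dirichlet
Laplacian in terms of the first.

Given a bounded domain $\Omega\subset\bbR^n$, $n\geq 2$, let
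\begin{equation}\lb{1.1}
0<\lambda_1(\Omega)<\lambda_2(\Omega)\leq\lambda_3(\Omega)\leq\cdots
\end{equation}
be the eigenvalues of the Dirichlet Laplacian in $L^2(\Omega)$, repeated
according to multiplicity. (Our notation is collected at the end of this
introduction.) For the unit ball $B$ one has
\begin{equation}\lb{1.2}
\lambda_1(B)=j_{n/2-1,1}^2,\quad
\lambda_2(B)=\cdots=\lambda_{n+1}(B)=j_{n/2,1}^2,\quad
\lambda_{n+2}(B)=j_{n/2+1,1}^2.
\end{equation}
Confirming a conjecture of Payne, P\'olya, and Weinberger \cite{PPW56},
Ashbaugh and Benguria \cite{AB92} proved that balls maximize
$\lambda_2/\lambda_1$. According to \eqref{1.2}, the next index at which the
spectrum of a ball jumps is $n+2$, and it has been conjectured that
\begin{equation}\lb{1.3}
\f{\lambda_{n+2}(\Omega)}{\lambda_1(\Omega)}\leq
\f{j_{n/2+1,1}^2}{j_{n/2-1,1}^2}
\end{equation}
for all bounded domains $\Omega\subset\bbR^n$. For this and related problems
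we refer to Ashbaugh \cite{As99a}, \cite{As99b} and Henrot \cite{He06},
Ch.~6.

Several of the related problems have recently seen decisive progress. The
sharp bound on $\lambda_5/\lambda_4$ was obtained by Song and Zhang
\cite{SZ26}, the sharp bound on all consecutive ratios in the plane by Huang,
Song, Zhou, and Zou \cite{HSZZ26}, and the sharp bound on the sum of the first
$n$ reciprocal gaps by Li, Tang, and Zhang \cite{LTZ26}. For the sum
$(\lambda_2+\cdots+\lambda_{n+1})/\lambda_1$ see \cite{Sum26}. In all these
inequalities the extremal constant is governed by $j_{n/2,1}/j_{n/2-1,1}$,
that is, by spherical harmonics of degree one. To the best of our knowledge,
\eqref{1.3}, which involves harmonics of degree two, has not been established
in any dimension $n\geq2$. Bounds on $\lambda_{n+2}/\lambda_1$ do follow from
Yang's inequality \cite{Ya91} (see also \cite{CY07}),
\begin{equation}\lb{1.4}
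\lambda_{n+2}\leq\bigg(1+\f4n\bigg)\f{\lambda_1+\cdots+\lambda_{n+1}}{n+1}.
\end{equation}
However, even if one inserts the eigenvalues of a ball on the right-hand side
of \eqref{1.4}, the resulting constant exceeds that in \eqref{1.3} by an
amount of order $n^{-5/3}$.

Our principal result, Theorem~\ref{t4.5}, states that there is an $n_0\in\bbN$
such that \eqref{1.3} holds for all $n\geq n_0$ and all bounded domains
$\Omega\subset\bbR^n$, with equality only for balls (up to sets of capacity
zero). We emphasize that this does not settle the conjecture in full. We have
not computed $n_0$, and for general domains the dimensions $2\leq n<n_0$, in
particular the plane, remain open.

As in \cite{AB92}, our trial functions are products of the ground state $\phi$
of $\Omega$ and quotients of eigenfunctions of a ball, now of degree two.
There are about $n^2/2$ of them, and the $n$ coordinates of their center no
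longer suffice to make them orthogonal to the first $n+1$ eigenfunctions. We
therefore give up orthogonality. We show that the sum of their energies falls
short of the value for a ball by an explicit quantity $\calS\geq0$, and we
remove their interaction with the lower modes by passing to a Schur
complement. In high dimensions this costs only $O(n^{-1/3})\calS$.

In Section~\ref{s2} we construct the radial functions attached to the unit
ball and estimate them, uniformly in $n$, in a boundary layer of width
$n^{-2/3}$.

Section~\ref{s3} contains an identity for $\calS$, which takes the place of
Chiti's comparison theorem \cite{Ch82} in the argument of \cite{AB92}.
(Rearrangement is not used in this paper. Quadratic form identities and
inequalities also underlie the work on consecutive ratios in \cite{SZ26} and
\cite{HSZZ26}.) We then show that $\calS$ controls the nonradial moments of
$\phi^2$.

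In Section~\ref{s4} we prove that a domain with large $\lambda_{n+2}$ has a
spectral gap of order $n$. Here we count eigenvalues on nodal domains, a
device taken from Ashbaugh and Benguria \cite{AB93b}. The moments of harmonic
polynomials are then estimated by iterating the resulting Poincar\'e
inequality, a technique familiar from the theory of concentration of measure
(cf., e.g., \cite{AW15}). We conclude that section with the proof of
\eqref{1.3}.

Section~\ref{s5} illustrates the method in the simpler case of symmetric
domains, where it applies in every dimension.

We close with a few words on notation. A domain is a nonempty connected open
set, and elements of $H^1_0(\Omega)$ are extended by zero to $\bbR^n$. All
functions are real-valued. We write $r=|x|$ and $\hat x=x/r$, and identify a
function of $r$ with the corresponding radial function on $\bbR^n$. The open
unit ball centered at the origin is $B$. The $k$th positive zero of the Bessel
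function $J_\nu$ is $j_{\nu,k}$. Vectors, matrices, and tensors carry the
Euclidean (Hilbert--Schmidt) scalar product $(\cdot\,,\cdot)$ and norm
$|\cdot|$. For a symmetric traceless tensor $T$ of order $\ell$,
$P_T(x)=(T,x^{\otimes\ell})$ is the associated harmonic polynomial. The
letters $c,C$ denote positive absolute constants which may change from line to
line, and ``$n$ large'' means that $n$ exceeds an absolute constant. In
particular, none of these depends on $\Omega$.

\section{Construction of the Radial Comparison Functions}\lb{s2}

This section is concerned with the unit ball only. We abbreviate
\begin{equation}\lb{2.1}
\nu=\f n2-1,\quad \alpha=j_{\nu,1},\quad \beta=j_{\nu+2,1},\quad
\omega=\beta^2-\alpha^2.
\end{equation}
The expansion $j_{\nu,1}=\nu+a_1\nu^{1/3}+a_2\nu^{-1/3}+O(\nu^{-1})$ as
$\nu\to\infty$, with $a_1=1.855\ldots$ (cf.~\cite{AS72}, 9.5.14), yields
\begin{equation}\lb{2.2}
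\alpha^2=\nu^2+2a_1\nu^{4/3}+O(\nu^{2/3}),\quad
\omega=2n+\f{16}{3}a_1\nu^{1/3}+O(1).
\end{equation}

The ground state of $B$ is $\phi_0(r)=r^{-\nu}J_\nu(\alpha r)$. For $0<r<1$ we
introduce
\begin{equation}\lb{2.3}
p(r)=\f{2rJ_\nu(\alpha r)^2}{J_\nu'(\alpha)^2},\quad
b(r)=-\f{\phi_0'(r)}{\phi_0(r)}
=\sum_{k=1}^\infty\f{2\alpha^2r}{j_{\nu,k}^2-\alpha^2r^2}.
\end{equation}
Then $\int_0^1p\,dr=1$ by Lommel's integral (for this and the partial fraction
expansion in \eqref{2.3} see \cite{Wa44}, Sects.~5.11 and 15.41), and
\begin{equation}\lb{2.4}
\f{p'}{p}=\f{n-1}{r}-2b,\quad b'+\f{n-1}{r}\,b=\alpha^2+b^2.
\end{equation}
By \eqref{2.3}, $b(r)/r$ increases strictly from $\alpha^2/n$ to $+\infty$. In
particular, $b$ is increasing and $p$ is log-concave.

Next we define
\begin{equation}\lb{2.5}
G(r)=\begin{cases}
\gamma\,J_{\nu+2}(\beta r)/J_\nu(\alpha r), & 0\leq r<1,\\
1, & r\geq1,
\end{cases}
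\qquad h(r)=\f{G(r)}{r^2},\qquad w(r)=1-G(r)^2,
\end{equation}
where $\gamma>0$ is chosen to make $G$ continuous. On $[0,1]$ the function $h$
is positive and real-analytic in $r^2$. Bessel's equation takes the form
\begin{equation}\lb{2.6}
(pG')'=\bigg(\f{2n}{r^2}-\omega\bigg)pG,\quad 0<r<1.
\end{equation}

\begin{lemma}\lb{l2.1}
Let $n\geq2$. Then\\
(i) $\omega>2n$, $G'>0$ on $(0,1)$, and $G'(1)=0$.\\
(ii) $\omega>4\alpha^2/n$, and $0\leq -rh'\leq2h$ on $(0,\infty)$.\\
(iii) For $n$ large,
\begin{equation}\lb{2.7}
h\leq C,\quad r^2h\leq1,\quad |h'|\leq3rh \ \text{ on } (0,\infty).
\end{equation}
\end{lemma}
\begin{proof}
(i) The function $pG'$ vanishes at $0$ and at $1$, and the factor
$2nr^{-2}-\omega$ in \eqref{2.6} is strictly decreasing. Hence this factor
changes sign in $(0,1)$, from plus to minus, and $pG'>0$ in $(0,1)$. Since $p$
has a double zero at $1$, \eqref{2.6} gives $pG'=O((1-r)^3)$, and so
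$G'(1)=0$.

(ii) From \eqref{2.4} and \eqref{2.6} one computes
\begin{equation}\lb{2.8}
(r^4ph')'=\bigg(\f{4b}{r}-\omega\bigg)r^4ph,\quad 0<r<1.
\end{equation}
Again $r^4ph'$ vanishes at both endpoints, and now the factor $4b/r-\omega$ is
strictly increasing. Thus it is negative near $0$, which means
$\omega>4\alpha^2/n$, and $h'<0$ on $(0,1)$. The inequality $-rh'\leq2h$ is
equivalent to $G'\geq0$. For $r\geq1$ one has $h=r^{-2}$.

(iii) On $(0,1)$ let $q=rG'/G\geq0$ and $z=2-q=-rh'/h\geq0$. By \eqref{2.4}
and \eqref{2.6},
\begin{equation}\lb{2.9}
rz'=-z(n+q)-2rbq+\omega r^2\leq-nz+\omega r^2.
\end{equation}
Hence $(r^nz)'\leq\omega r^{n+1}$, and $z\leq\omega r^2/(n+2)\leq3r^2$ for $n$
large by \eqref{2.2}. Since $h(1)=1$, this gives $h\leq e^{3/2}$ on $[0,1]$.
The remaining assertions follow from $G\leq1$ and from $h=r^{-2}$ for
$r\geq1$.
\end{proof}

The weight $w$ vanishes to second order at $r=1$. The following result
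quantifies this, and provides the one-dimensional estimate needed to compensate
for it. We write $p_\ell(r)=r^\ell p(r)$.

\begin{lemma}\lb{l2.2}
There is an absolute constant $\delta>0$ such that the following holds for $n$
large and $\ell\in\{1,2,3\}$, with
\begin{equation}\lb{2.10}
\sigma=\delta n^{-2/3},\quad \zeta(r)=\min\{1,(1-r)/\sigma\},\quad
0\leq r\leq1.
\end{equation}
(i) $w\geq c\,n^{-1}\zeta^2$ on $[0,1]$.\\
(ii) $\int_0^1p_\ell\,\zeta\,dr\geq c$.\\
(iii) If $|f|\leq1$ and $\int_0^1p_\ell f\,dr=0$, then
\begin{equation}\lb{2.11}
\bigg|\int_0^rp_\ell f\,dt\bigg|\leq C\sigma\zeta(r)p_\ell(r),\quad 0<r<1.
\end{equation}
\end{lemma}
\begin{proof}
Put $s=1-r$ and $I=[1-\sigma,1]$. The function $U=p^{1/2}$ satisfies
\begin{equation}\lb{2.12}
U''=-\bigg(\alpha^2-\f{\nu^2-1/4}{r^2}\bigg)U,\quad U(1)=0,\quad
U'(1)=-2^{1/2}\alpha.
\end{equation}
By \eqref{2.2}, there is an absolute constant $K$ such that the coefficient in
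\eqref{2.12} is bounded in modulus by $Kn^{4/3}$ on $I$ whenever
$\delta\leq1$. We require $K\delta^2\leq1/2$. If $M=\sup_IU/s$, Taylor's formula
gives $|U-2^{1/2}\alpha s|\leq Ms/12$ on $I$. Hence
$M\leq\f{12}{11}2^{1/2}\alpha$, and
\begin{equation}\lb{2.13}
c\,n^2s^2\leq p_\ell\leq p\leq Cn^2s^2 \ \text{ on } I.
\end{equation}
Since $2n(r^{-2}-1)\leq5\delta n^{1/3}$ on $I$, \eqref{2.2} permits us to fix
$\delta$ so small that, in addition, $\omega-2nr^{-2}\geq c\,n^{1/3}$ on $I$.

(i) One has $G\geq r^2\geq1/2$ on $I$, because $h$ decreases. By \eqref{2.6}
and \eqref{2.13},
\begin{equation}\lb{2.14}
G'(r)=\f1{p(r)}\int_r^1\bigg(\omega-\f{2n}{t^2}\bigg)pG\,dt
\geq c\,n^{1/3}s,\quad r\in I.
\end{equation}
Thus $w\geq1-G\geq c\,n^{1/3}s^2\geq c\,n^{-1}\zeta^2$ on $I$. As $w$ is
decreasing, the inequality extends to $[0,1]$.

(ii) By \eqref{2.13}, the integral over $I$ is at least
$c\,n^2\sigma^3\geq c$.

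(iii) For $r\in I$, the left-hand side of \eqref{2.11} is at most
$\int_r^1p_\ell\,dt\leq Csp_\ell(r)$ by \eqref{2.13}. Since $p_\ell$ (extended
by zero to negative arguments) is log-concave, $p_\ell(r-t)/p_\ell(r)$ is
nondecreasing in $r\in(0,1)$ for each $t>0$. Consequently, for
$r\leq1-\sigma$,
\begin{equation}\lb{2.15}
\f1{p_\ell(r)}\int_0^rp_\ell\,dt\leq
\f1{p_\ell(1-\sigma)}\int_0^{1-\sigma}p_\ell\,dt\leq\f{C}{n^2\sigma^2}
\leq C\sigma. \qedhere
\end{equation}
\end{proof}

\section{On the Deviation of a Ground State from That of the Ball}\lb{s3}

Since \eqref{1.3} is invariant under dilations and translations, we may adopt
the following normalization.

\begin{hypothesis}\lb{h3.1}
Let $\Omega\subset\bbR^n$, $n\geq2$, be a bounded domain with
$\lambda_1(\Omega)=\alpha^2$, and let $\phi\in H_0^1(\Omega)$ be its ground
state, with $\phi>0$ in $\Omega$. Assume that
\begin{equation}\lb{3.1}
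\int\phi^2\,dx=1,\quad \int x\,\phi^2\,dx=0.
\end{equation}
\end{hypothesis}

We write $\la u\ra=\int u\,\phi^2\,dx$. If $u$ is locally Lipschitz on $\bbR^n$,
then $u\phi\in H_0^1(\Omega)$, and for $\theta\in\bbR$ the eigenvalue equation
gives
\begin{equation}\lb{3.2}
\int\big(|\nabla(u\phi)|^2-(\alpha^2+\theta)(u\phi)^2\big)\,dx
=\gq_\theta(u,u),\quad
\gq_\theta(u,v)=\la\nabla u\cdot\nabla v-\theta uv\ra.
\end{equation}
We abbreviate $\gq_\theta(u)=\gq_\theta(u,u)$. The covariance matrix
$\Sigma=\la x\otimes x\ra$ satisfies
\begin{equation}\lb{3.3}
\tr\Sigma\geq\f{n^2}{4\alpha^2},
\end{equation}
since $n=-2\int\phi\,x\cdot\nabla\phi\,dx\leq2\alpha(\tr\Sigma)^{1/2}$. By
\eqref{3.1},
\begin{equation}\lb{3.4}
\gq_\theta(t+a\cdot x)=-\theta t^2+|a|^2-\theta(a,\Sigma a),\quad
t\in\bbR,\ a\in\bbR^n.
\end{equation}

Let $\calA$ be the space of real symmetric traceless $n\times n$ matrices. In
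the following, $\sum_A$ denotes the sum over an orthonormal basis of $\calA$.
Our trial functions are $g_A\phi$, where
\begin{equation}\lb{3.5}
g_A(x)=\gamma_n\,h(r)\,(x,Ax),\quad A\in\calA,\quad
\gamma_n=\big(n/(n-1)\big)^{1/2}.
\end{equation}
We measure the deviation of $\phi$ from the ground state of $B$ by
\begin{equation}\lb{3.6}
\calS=\int_Bw\,|e|^2\,dx+
\int_{\bbR^n\backslash B}\bigg(\omega-\f{2n}{r^2}\bigg)\phi^2\,dx,
\end{equation}
where
\begin{equation}\lb{3.7}
e=\nabla\phi+b\,\phi\,\hat x=\phi_0\nabla(\phi/\phi_0)\ \text{ in } B.
\end{equation}
Both terms in \eqref{3.6} are nonnegative by Lemma~\ref{l2.1}\,(i).

\begin{lemma}\lb{l3.2}
Assume Hypothesis~\ref{h3.1}. Then $\calS$ is finite and
\begin{equation}\lb{3.8}
\sum_A\gq_\theta(g_A)=-\calS+(\omega-\theta)\la G^2\ra,\quad\theta\in\bbR.
\end{equation}
If $\calS=0$, then $\Omega\subseteq B$ and $H_0^1(\Omega)=H_0^1(B)$.
\end{lemma}
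\begin{proof}
The spherical harmonics $Y_A=\gamma_n(\hat x,A\hat x)$ satisfy
$\sum_AY_A^2=\gamma_n^2|\hat x\otimes\hat x-n^{-1}I|^2=1$, and they belong to
the eigenvalue $2n$ of the Laplacian on the sphere. Therefore,
\begin{equation}\lb{3.9}
\sum_Ag_A^2=G^2,\quad \sum_A|\nabla g_A|^2=(G')^2+\f{2n}{r^2}G^2.
\end{equation}
By Lemma~\ref{l2.1}\,(i), $w$ belongs to $C^{1,1}(\bbR^n)$, and the vector field
$wb\hat x$, extended by zero outside $B$, is Lipschitz. Testing the equation for
$\phi$ with $w\phi$ gives
\begin{equation}\lb{3.10}
\int_Bw|\nabla\phi|^2\,dx=\int_B\big(\alpha^2w+\tfrac12\Delta w\big)\phi^2\,dx,
\end{equation}
while $\dv(wb\hat x)=bw'+w(\alpha^2+b^2)$ by \eqref{2.4}. Expanding $|e|^2$
and integrating the mixed term by parts, one infers
\begin{equation}\lb{3.11}
\int_Bw|e|^2\,dx=\int_B\big(\tfrac12\Delta w-bw'\big)\phi^2\,dx.
\end{equation}
By \eqref{2.4} and \eqref{2.6},
\begin{equation}\lb{3.12}
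\tfrac12\Delta w-bw'=-\f{(pGG')'}{p}=\omega G^2-(G')^2-\f{2n}{r^2}G^2
\ \text{ in } B.
\end{equation}
Since $G=1$ outside $B$, this shows that
$\calS=\la\omega G^2-(G')^2-2nr^{-2}G^2\ra$, and \eqref{3.8} follows from
\eqref{3.9}.

If $\calS=0$, then $\phi$ vanishes a.e.~outside $B$ and is a multiple of $\phi_0$
in $B$. Hence $\Omega\subseteq B$. Moreover, every element of $C_0^\infty(B)$ is
of the form $u\phi$ with $u$ smooth, and so lies in $H_0^1(\Omega)$.
\end{proof}

Next we compute the interaction of $g_A$ with linear functions. Let
$e_1,\dots,e_n$ be the standard basis of $\bbR^n$.

\begin{lemma}\lb{l3.3}
Assume Hypothesis~\ref{h3.1}, let $\theta\in\bbR$, and put
\begin{equation}\lb{3.13}
\eta_3=\f{h'}{r}-\theta h,\quad \eta_1=2h+\f{2r^2}{n+2}\,\eta_3.
\end{equation}
Let $m_1=\la\eta_1x\ra\in\bbR^n$, and let $m_3$ be the symmetric traceless
tensor of order three such that $\la\eta_3P_T\ra=(m_3,T)$ for all symmetric
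traceless $T$ of order three. Then
\begin{equation}\lb{3.14}
\sum_A\sum_{j=1}^n\gq_\theta(g_A,x_j)^2\leq4\big(n|m_1|^2+|m_3|^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Differentiating \eqref{3.5}, one finds
\begin{equation}\lb{3.15}
\gq_\theta(g_A,x_j)=\gamma_n\big\la2h\,(Ax)_j+\eta_3\,x_j(x,Ax)\big\ra.
\end{equation}
Since $\Delta(x_j(x,Ax))=4(Ax)_j$ and $\Delta(r^2(Ax)_j)=(2n+4)(Ax)_j$, one has
\begin{equation}\lb{3.16}
x_j(x,Ax)=P_{T_{A,j}}(x)+\f{2r^2}{n+2}(Ax)_j,
\end{equation}
where $T_{A,j}$ is the orthogonal projection of $e_j\otimes A$ onto the
symmetric traceless tensors. Consequently,
\begin{equation}\lb{3.17}
\gq_\theta(g_A,x_j)=\gamma_n\big((Am_1)_j+(m_3,e_j\otimes A)\big).
\end{equation}
By Bessel's inequality, $\sum_A|Am_1|^2\leq n|m_1|^2$ and
$\sum_{A,j}(m_3,e_j\otimes A)^2\leq|m_3|^2$. As $\gamma_n^2\leq2$, this proves
\eqref{3.14}.
\end{proof}

The quantities $m_1$ and $m_3$ vanish if $\phi$ is radial. The next lemma bounds
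quantities of this type in terms of $\calS$.

\begin{lemma}\lb{l3.4}
Assume Hypothesis~\ref{h3.1} with $n$ large. Let $P$ be a homogeneous harmonic
polynomial of degree $\ell\in\{1,2,3\}$, and let $\eta=\eta(r)$ be continuous on
$(0,\infty)$ with $|\eta|\leq1$. Then
\begin{equation}\lb{3.18}
\la\eta P\ra^2\leq C\calS\big(n^{-1}\la|\nabla P|^2\ra+n^{-1/3}\la P^2\ra\big).
\end{equation}
If $\int_0^1p_\ell\,\eta\,dr=0$, then the term $n^{-1}\la|\nabla P|^2\ra$ may be
omitted.
\end{lemma}
\begin{proof}
Define
\begin{equation}\lb{3.19}
\kappa=\f{\int_0^1p_\ell\,\eta\,dr}{\int_0^1p_\ell\,\zeta\,dr},\qquad
\xi(r)=\f1{p_\ell(r)}\int_0^rp_\ell\,(\eta-\kappa\zeta)\,dt.
\end{equation}
By Lemma~\ref{l2.2}\,(ii) and (iii), $|\kappa|\leq C$ and
$|\xi|\leq C\sigma\zeta$. For fixed $n$ one has $\xi=O(r(1-r))$ and
$p_\ell'/p_\ell=O(1/(r(1-r)))$, so $\xi$ is Lipschitz on $[0,1]$. Thus
\begin{equation}\lb{3.20}
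Z=\xi P\,\hat x-\f{\kappa\,\zeta}{\ell(n+\ell-2)}\,W,\qquad
W=r^2\nabla P-\ell P\,x,
\end{equation}
is a Lipschitz vector field on $\ol B$ which vanishes on $\partial B$. The field
$W$ is $r^2$ times the tangential part of $\nabla P$, and
$\dv W=-\ell(n+\ell-2)P$. Using \eqref{2.4}, one obtains
\begin{equation}\lb{3.21}
\dv Z-2b\,\hat x\cdot Z=\f{(p_\ell\,\xi)'}{p_\ell}P+\kappa\zeta P=\eta P
\ \text{ in } B,
\end{equation}
and an integration by parts yields
\begin{equation}\lb{3.22}
\int_B\eta P\,\phi^2\,dx=-2\int_B\phi\,Z\cdot e\,dx.
\end{equation}
By Lemma~\ref{l2.2}\,(i),
\begin{equation}\lb{3.23}
\f{|Z|^2}{w}\leq Cn\big(\sigma^2P^2+\kappa^2n^{-2}|\nabla P|^2\big)
\leq C\big(n^{-1/3}P^2+\kappa^2n^{-1}|\nabla P|^2\big)\ \text{ in } B.
\end{equation}
Hence the Cauchy--Schwarz inequality and \eqref{3.6} imply
\begin{equation}\lb{3.24}
\bigg(\int_B\eta P\,\phi^2\,dx\bigg)^2\leq
C\calS\big(n^{-1/3}\la P^2\ra+\kappa^2n^{-1}\la|\nabla P|^2\ra\big).
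\end{equation}
Finally, by \eqref{3.6} and \eqref{2.2},
\begin{equation}\lb{3.25}
\bigg(\int_{\bbR^n\backslash B}\eta P\,\phi^2\,dx\bigg)^2\leq
\la P^2\ra\int_{\bbR^n\backslash B}\phi^2\,dx\leq
\f{\calS\la P^2\ra}{\omega-2n}\leq Cn^{-1/3}\calS\la P^2\ra.
\end{equation}
Both assertions follow from \eqref{3.24} and \eqref{3.25}.
\end{proof}

\section{On Domains with a Large $(n+2)$-nd Eigenvalue}\lb{s4}

In this section we study domains which violate \eqref{1.3} or come close to
doing so.

\begin{hypothesis}\lb{h4.1}
In addition to Hypothesis~\ref{h3.1}, suppose that $n$ is large and that
$\lambda_{n+2}(\Omega)\geq\beta^2-1$.
\end{hypothesis}

Under this hypothesis we put
\begin{equation}\lb{4.1}
\varepsilon=\max\{0,\beta^2-\lambda_{n+2}(\Omega)\}\in[0,1],\quad
\theta=\omega-\varepsilon,\quad \gq=\gq_\theta.
\end{equation}
By \eqref{2.2},
\begin{equation}\lb{4.2}
2n<\theta\leq3n,\quad \lambda_{n+2}(\Omega)\geq\alpha^2+\theta.
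\end{equation}
In view of \eqref{3.2} and the min-max principle, $\gq$ cannot be negative
definite on a space of locally Lipschitz functions of dimension $n+2$.

We start by showing that $\Omega$ has a large spectral gap. For this purpose we
recall that every bounded domain $D\subset\bbR^n$ satisfies
\begin{equation}\lb{4.3}
\sum_{j=1}^n\big(\lambda_{j+1}(D)-\lambda_1(D)\big)\leq4\lambda_1(D)
\end{equation}
(see \cite{PPW56} for $n=2$ and \cite{AB93a} in general). Indeed, if $\psi$ is
the normalized ground state of $D$, one can choose the origin and the
orthonormal coordinates so that $x_j\psi$ is orthogonal to the first $j$
eigenfunctions. Then
$\lambda_{j+1}(D)-\lambda_1(D)\leq\|x_j\psi\|^{-2}\leq4\|\partial_j\psi\|^2$.

\begin{lemma}\lb{l4.2}
Assume Hypothesis~\ref{h4.1}. Then
$\lambda_2(\Omega)-\lambda_1(\Omega)\geq n/10$. Consequently, for all locally
Lipschitz $u$,
\begin{equation}\lb{4.4}
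\la u^2\ra-\la u\ra^2\leq\f{10}{n}\la|\nabla u|^2\ra,
\end{equation}
and in particular, $0\leq\Sigma\leq(10/n)I$.
\end{lemma}
\begin{proof}
For a bounded domain $D\subset\bbR^n$, let $N(D)$ be the number of its
eigenvalues not exceeding $\alpha^2+2n$. By \eqref{4.2}, $N(\Omega)\leq n+1$.

Fix $a,a'\in[0,1)$ and suppose that $\lambda_1(D)\leq\alpha^2+an$ and
$\lambda_2(D)-\lambda_1(D)\geq a'n$. If exactly $m$ of the numbers
$\lambda_2(D),\dots,\lambda_{n+1}(D)$ are at most $\alpha^2+2n$, then \eqref{4.3}
and \eqref{2.2} give
\begin{equation}\lb{4.5}
m\,a'n+(n-m)(2-a)n\leq4\alpha^2+4n=(1+o(1))n^2.
\end{equation}
Here and below $o(1)$ depends on $n$ only. Therefore,
\begin{equation}\lb{4.6}
N(D)\geq m\geq\f{1-a-o(1)}{2-a-a'}\,n.
\end{equation}

We also recall that a second eigenfunction of $D$ has two nodal domains
$D',D''$, that $\lambda_1(D')=\lambda_1(D'')=\lambda_2(D)$, and that
$N(D)\geq N(D')+N(D'')$.

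Now let $D$ be any bounded domain with $\lambda_1(D)\leq\alpha^2+n/10$. If
$\lambda_2(D)-\lambda_1(D)\geq n/2$, then \eqref{4.6} with $(a,a')=(1/10,1/2)$
gives $N(D)\geq(9/14-o(1))n$. Otherwise, \eqref{4.6} applies to $D'$ and $D''$
with $(a,a')=(3/5,0)$, and gives $N(D'),N(D'')\geq(2/7-o(1))n$. In either case,
\begin{equation}\lb{4.7}
N(D)\geq(4/7-o(1))n.
\end{equation}
If $\lambda_2(\Omega)$ were less than $\alpha^2+n/10$, then \eqref{4.7} would hold
for both nodal domains of a second eigenfunction of $\Omega$. This would imply
$N(\Omega)\geq(8/7-o(1))n>n+1$, a contradiction.

Inequality \eqref{4.4} follows from \eqref{3.2}, since $(u-\la u\ra)\phi$ is
orthogonal to $\phi$.
\end{proof}

The following estimate replaces the orthogonality conditions which are not
available for the functions $g_A\phi$.

\begin{lemma}\lb{l4.3}
Assume Hypothesis~\ref{h4.1}. Let $E\subseteq\bbR^n$ be a subspace such that
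\begin{equation}\lb{4.8}
\gq(a\cdot x)\leq-|a|^2/2,\quad a\in E,
\end{equation}
and let $\Pi_E$ be the orthogonal projection onto $E$. Then, with
$v_A=(\gq(g_A,x_j))_{j=1}^n\in\bbR^n$,
\begin{equation}\lb{4.9}
\calS\leq\varepsilon+C\,\f{n-\dim E}{n}+\theta\sum_A\la g_A\ra^2
+2\sum_A|\Pi_Ev_A|^2.
\end{equation}
Moreover,
\begin{equation}\lb{4.10}
\calS\leq C.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{3.4} and \eqref{4.8}, $\gq$ is negative definite on
$\calV=\{t+a\cdot x\,|\,t\in\bbR,\ a\in E\}$. Let $\wti g_A$ be the unique
element of $g_A+\calV$ which is $\gq$-orthogonal to $\calV$. It depends linearly
on $A$, and
\begin{equation}\lb{4.11}
\wti\gq(A)=\gq(\wti g_A)=\max_{v\in\calV}\gq(g_A+v),\quad A\in\calA,
\end{equation}
is a quadratic form on $\calA$. If $\wti\gq$ is negative definite on a subspace
of dimension $m$, then $\gq$ is negative definite on a space of dimension
$1+\dim E+m$. Hence $\wti\gq$ has at most $n-\dim E$ negative eigenvalues.

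By Lemma~\ref{l2.1}, $|\nabla g_A|\leq\gamma_n(2h+r|h'|)|Ax|\leq C|Ax|$. Thus
$\la|\nabla g_A|^2\ra\leq C\tr(A\Sigma A)\leq C|A|^2/n$ by Lemma~\ref{l4.2}.
Choosing $v=-\la g_A\ra$ in \eqref{4.11} and using \eqref{4.4}, one obtains
\begin{equation}\lb{4.12}
\wti\gq(A)\geq-\theta\big(\la g_A^2\ra-\la g_A\ra^2\big)\geq-\f Cn|A|^2.
\end{equation}
It follows that
\begin{equation}\lb{4.13}
\sum_A\wti\gq(A)\geq-C\,\f{n-\dim E}{n}.
\end{equation}
On the other hand, for $t\in\bbR$ and $a\in E$,
\begin{align}
\gq(g_A+t+a\cdot x)&\leq\gq(g_A)-2\theta t\la g_A\ra-\theta t^2
+2a\cdot v_A-|a|^2/2\no\\
&\leq\gq(g_A)+\theta\la g_A\ra^2+2|\Pi_Ev_A|^2.\lb{4.14}
\end{align}
Since $\sum_A\gq(g_A)\leq-\calS+\varepsilon$ by \eqref{3.8}, a comparison of
\eqref{4.13} and \eqref{4.14} proves \eqref{4.9}.

Finally, $0\leq\la h\,x\otimes x\ra\leq C\Sigma\leq(C/n)I$, and so
\begin{equation}\lb{4.15}
\sum_A\la g_A\ra^2\leq\gamma_n^2\,|\la h\,x\otimes x\ra|^2\leq C/n.
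\end{equation}
Thus \eqref{4.9} with $E=\{0\}$ yields \eqref{4.10}.
\end{proof}

With \eqref{4.10} at our disposal, Lemma~\ref{l3.4} becomes explicit.

\begin{lemma}\lb{l4.4}
Assume Hypothesis~\ref{h4.1}, and let $\eta=\eta(r)$ be continuous on
$(0,\infty)$ with $|\eta|\leq1$. If $T$ is a symmetric traceless tensor of order
$\ell\in\{1,2,3\}$, then
\begin{equation}\lb{4.16}
\la P_T^2\ra\leq Cn^{-\ell}|T|^2,\qquad
\la\eta P_T\ra^2\leq C\calS\,n^{-\ell}|T|^2.
\end{equation}
For $\ell=1$ one has the stronger estimate
\begin{equation}\lb{4.17}
|\la\eta\,x\ra|^2\leq C\calS\,n^{-4/3}.
\end{equation}
\end{lemma}
\begin{proof}
We proceed by induction on $\ell$. First we note that
\begin{equation}\lb{4.18}
\la|\nabla P_T|^2\ra\leq Cn^{1-\ell}|T|^2.
\end{equation}
This is clear for $\ell=1$. For $\ell\geq2$ it follows from the first inequality
in \eqref{4.16} for order $\ell-1$, because $\partial_jP_T=\ell P_{T_j}$, where
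the slices $T_j$ of $T$ are symmetric and traceless and $\sum_j|T_j|^2=|T|^2$.
Combining \eqref{4.4}, \eqref{4.18}, and Lemma~\ref{l3.4} with $\eta=1$, one
infers
\begin{equation}\lb{4.19}
\la P_T^2\ra\leq C(1+\calS)n^{-\ell}|T|^2+Cn^{-1/3}\calS\la P_T^2\ra.
\end{equation}
By \eqref{4.10}, the last term can be absorbed into the left-hand side for $n$
large. This proves the first inequality in \eqref{4.16}. The second follows from
the first, \eqref{4.18}, and \eqref{3.18}.

To prove \eqref{4.17}, put
$\bar\eta=\int_0^1p_1\eta\,dr\big/\int_0^1p_1\,dr\in[-1,1]$. By \eqref{3.1},
$\la\eta\,x\ra=\la(\eta-\bar\eta)x\ra$, and the last assertion of
Lemma~\ref{l3.4} applies to $(\eta-\bar\eta)/2$. Hence
\begin{equation}\lb{4.20}
\la\eta\,a\cdot x\ra^2\leq Cn^{-1/3}\calS\,(a,\Sigma a)
\leq C\calS\,n^{-4/3}|a|^2,\quad a\in\bbR^n. \qedhere
\end{equation}
\end{proof}

We can now prove the principal result of this paper.

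\begin{theorem}\lb{t4.5}
There is an $n_0\in\bbN$ such that the following holds for all $n\geq n_0$ and
all bounded domains $\Omega\subset\bbR^n$.\\
(i) One has
\begin{equation}\lb{4.21}
\f{\lambda_{n+2}(\Omega)}{\lambda_1(\Omega)}\leq
\f{j_{n/2+1,1}^2}{j_{n/2-1,1}^2}.
\end{equation}
(ii) Equality holds in \eqref{4.21} if and only if $\Omega$ is obtained from an
open ball by removing a relatively closed set of capacity zero.\\
(iii) If $\Omega$ is normalized as in Hypothesis~\ref{h3.1} and $\calS$ is given
by \eqref{3.6}, then
\begin{equation}\lb{4.22}
\lambda_{n+2}(\Omega)\leq j_{n/2+1,1}^2-\min\{1,\calS/2\}.
\end{equation}
\end{theorem}
\begin{proof}
We normalize $\Omega$ as in Hypothesis~\ref{h3.1}. If
$\lambda_{n+2}(\Omega)<\beta^2-1$, then \eqref{4.21} and \eqref{4.22} hold with
strict inequality. We may therefore assume Hypothesis~\ref{h4.1}. Let $E$ be the
span of the eigenvectors of $\Sigma$ with eigenvalue at least $3/(4n)$. Since
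$\theta>2n$, \eqref{3.4} shows that $E$ satisfies \eqref{4.8}. We estimate the
last three terms in \eqref{4.9} in turn.

The second inequality in \eqref{4.16}, with $\ell=2$ and $\eta=1$, states that
\begin{equation}\lb{4.23}
\big|\Sigma-n^{-1}(\tr\Sigma)I\big|^2\leq C\calS\,n^{-2}.
\end{equation}
By \eqref{3.3} and \eqref{2.2}, $\tr\Sigma\geq7/8$ for $n$ large. Each eigenvalue
of $\Sigma$ below $3/(4n)$ thus contributes at least $(8n)^{-2}$ to the left-hand
side of \eqref{4.23}, and so
\begin{equation}\lb{4.24}
n-\dim E\leq C\calS.
\end{equation}

Since $h\leq C$, \eqref{4.16} also gives $\la g_A\ra^2\leq C\calS n^{-2}|A|^2$
for all $A\in\calA$. The sum $\sum_A\la g_A\ra^2$ is the squared norm of the
linear functional $A\mapsto\la g_A\ra$, and hence
\begin{equation}\lb{4.25}
\theta\sum_A\la g_A\ra^2\leq C\calS\,n^{-1}.
\end{equation}

By \eqref{2.7} and \eqref{4.2}, the functions in \eqref{3.13} satisfy
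$|\eta_3|\leq(3+\theta)h\leq Cn$ and $|\eta_1|\leq C$. Thus \eqref{4.16} with
$\ell=3$ yields $|m_3|^2\leq C\calS n^{-1}$, and \eqref{4.17} yields
$|m_1|^2\leq C\calS n^{-4/3}$. By Lemma~\ref{l3.3},
\begin{equation}\lb{4.26}
\sum_A|\Pi_Ev_A|^2\leq\sum_A|v_A|^2\leq C\calS\,n^{-1/3}.
\end{equation}

Inserting \eqref{4.24}--\eqref{4.26} into \eqref{4.9} results in
$\calS\leq\varepsilon+Cn^{-1/3}\calS$. For $n$ large we conclude that
\begin{equation}\lb{4.27}
\calS\leq2\varepsilon.
\end{equation}
If $\lambda_{n+2}(\Omega)<\beta^2$, then \eqref{4.27} is \eqref{4.22}. If
$\lambda_{n+2}(\Omega)\geq\beta^2$, then $\varepsilon=0$ and hence $\calS=0$. In
this case Lemma~\ref{l3.2} gives $\Omega\subseteq B$ and
$H_0^1(\Omega)=H_0^1(B)$, that is, $B\backslash\Omega$ has capacity zero.
Removing a set of capacity zero does not change the spectrum, so
$\lambda_{n+2}(\Omega)=\beta^2$ by \eqref{1.2}. This proves (i)--(iii).
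\end{proof}

\begin{corollary}\lb{c4.6}
Let $n\geq n_0$. Then \eqref{4.21} holds for every nonempty bounded open set
$\Omega\subset\bbR^n$.
\end{corollary}
\begin{proof}
Some component $D$ of $\Omega$ satisfies $\lambda_1(D)=\lambda_1(\Omega)$, and
$\lambda_{n+2}(\Omega)\leq\lambda_{n+2}(D)$.
\end{proof}

\begin{remark}\lb{r4.7}
No compactness argument enters the proof, so $n_0$ could be computed from error
bounds for \eqref{2.2}. Since the final gain is only a factor $n^{-1/3}$, we
expect the value obtained in this manner to be large.
\end{remark}

\section{An Application to Symmetric Domains}\lb{s5}

The restriction on the dimension was needed only to bound the interaction of
$g_A$ with affine functions. If $\Omega$ is sufficiently symmetric, this
interaction vanishes, and Lemmas~\ref{l3.2} and \ref{l3.3} suffice.

\begin{theorem}\lb{t5.1}
Let $n\geq2$, and let $\Gamma$ be a subgroup of $O(n)$ which has no nonzero
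invariant homogeneous harmonic polynomial of degree one, two, or three. Then
assertions (i) and (ii) of Theorem~\ref{t4.5} hold for every bounded
$\Gamma$-invariant domain $\Omega\subset\bbR^n$.
\end{theorem}
\begin{proof}
We dilate $\Omega$ so that $\lambda_1(\Omega)=\alpha^2$. The normalized positive
ground state $\phi$ is $\Gamma$-invariant. For bounded radial $\eta$, the
functional $P\mapsto\la\eta P\ra$ on the homogeneous harmonic polynomials of
degree $\ell\in\{1,2,3\}$ is therefore represented by an invariant polynomial,
and so it vanishes. In particular, Hypothesis~\ref{h3.1} holds, $\Sigma$ is a
multiple of the identity, $\la g_A\ra=0$, and $m_1=0$, $m_3=0$. By
Lemma~\ref{l3.3}, each $g_A$ is $\gq_\omega$-orthogonal to the affine functions.
By \eqref{3.3} and Lemma~\ref{l2.1}\,(ii),
\begin{equation}\lb{5.1}
\omega\Sigma\geq\f{\omega n}{4\alpha^2}I>I,
\end{equation}
and so \eqref{3.4} shows that $\gq_\omega$ is negative definite on the affine
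functions.

If $\calS>0$, then \eqref{3.8} provides an $A\in\calA$ with $\gq_\omega(g_A)<0$.
Thus $\gq_\omega$ is negative definite on a space of dimension $n+2$, and
$\lambda_{n+2}(\Omega)<\beta^2$. If $\calS=0$, one concludes from
Lemma~\ref{l3.2} as in the proof of Theorem~\ref{t4.5}.
\end{proof}

\begin{example}\lb{e5.2}
The symmetry group of a cube satisfies the hypothesis of Theorem~\ref{t5.1} in
every dimension. So does a group of rotations of the plane of order at least
four. For planar domains with such a rotational symmetry one thus has
$\lambda_4/\lambda_1\leq j_{2,1}^2/j_{0,1}^2\approx4.56$.
\end{example}

\end{document}
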